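\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Time-Periodic Exponential Mixing and Optimal Enhanced Dissipation between No-Slip Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every bounded Lipschitz domain of $\R^d$, $d\ge2$, we construct a time-periodic, Lipschitz, divergence-free velocity field which vanishes on the walls and mixes all $H^1$ scalars at a common exponential rate. With diffusivity $\nu$ and insulating walls, the same field dissipates every scalar on the optimal time scale $|\log\nu|$. The regularity is sharp, since a smooth no-slip wall rules out exponential mixing for $C^1$ fields. The flow is assembled from non-monotonic piecewise linear shears, confined to thin cells which shrink towards the wall. These keep an invariant expanding cone at every scale, and they approximate a volume preserving random walk whose spectral gap follows from a weighted Poincar\'e inequality. We close by discussing the sharpness and the limits of the results.
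\end{abstract}

\section{Introduction}

A passive scalar $\rho$ carried by an incompressible velocity field $u$ in a container $\Omega$ obeys
\begin{equation}\label{eq:ad}
\partial_t\rho+u\cdot\nabla\rho=\nu\Delta\rho .
\end{equation}
When $\nu=0$ the scalar is drawn into filaments and may converge weakly to its mean. When $\nu>0$ diffusion erases the filaments. For Lipschitz $u$, the best possible outcomes are exponential mixing in the first case and dissipation in a time of order $|\log\nu|$ in the second. It is natural to ask whether a single periodic stirring protocol can achieve these for all initial data at once.

Without boundaries the answer is well developed. Cerbelli and Giona \cite{CG05} found a chaotic toral map built from a tent-shaped shear. Myers Hill, Sturman and Wilson \cite{MSW21} showed that, in a family of such non-monotonic maps, an invariant expanding cone and a growth lemma for line segments can replace a Markov partition. They obtained exponential mixing for two non-monotonic shears in \cite{MSW22}. Elgindi, Liss and Mattingly \cite{ELM} then proved both exponential mixing and the $|\log\nu|$ time scale for strong alternating sawtooth shears on $\mathbb T^2$. Smooth exponential mixers are known on tori and on the sphere when the stirring is random \cite{BCG23,Mel26,DN26}, and a smooth autonomous one on $\mathbb T^3$ was recently found in \cite{JZ26}.

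Bounded domains are less well understood. The flows of \cite{ACM19,YZ17} are tailored to the initial datum and are not periodic in time. Elgindi and Zlato\v s \cite{EZ19} built a time-periodic universal mixer on the cube. It slips along the walls, and its gradient is shown to lie in $L^p$ only for $p<(3+\sqrt5)/2$. They stress that bounded domains are the physically relevant setting, and leave open the existence of more regular universal mixers.

A viscous fluid also sticks to a stationary wall, and this no-slip condition is widely regarded as an obstruction. For a smooth incompressible flow the normal velocity vanishes quadratically at the wall, so unmixed fluid leaves it slowly. The resulting algebraic decay was predicted in \cite{CL03} and measured in \cite{Gou07}. The known remedy is to move the wall, at the price of an unmixed layer beside it \cite{TGD11}.

Here we show that the obstruction disappears in the Lipschitz class. The conclusions of \cite{ELM} hold with stationary no-slip walls, in every bounded Lipschitz domain and in every dimension. We know of no earlier time-periodic Lipschitz field with either property under the no-slip condition. Section \ref{sec:results} states the results and section \ref{sec:outline} outlines the proof. The flow is built in section \ref{sec:cells}. Mixing is proved in section \ref{sec:walk} and enhanced dissipation in section \ref{sec:diff}. Section \ref{sec:final} discusses sharpness, and the proof of one lemma is deferred to the appendix, section \ref{sec:app}.

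\section{Statement of Results}\label{sec:results}

A bounded domain $\Omega\subset\R^d$ is a \emph{John domain} if there are $p_0\in\Omega$ and $c>0$ such that every point can be joined to $p_0$ by a unit speed curve which, at time $s$, is at distance at least $cs$ from $\partial\Omega$. Every bounded Lipschitz domain is a John domain. We write $\Phi_t$ for the flow of $u$ from time $0$ to time $t$, and $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\Omega)$.

\begin{thm}\label{thm:mix}
Let $d\ge2$ and let $\Omega\subset\R^d$ be a bounded John domain. There is a Lipschitz field $u:\R\times\overline\Omega\to\R^d$, $1$-periodic in time, with $\dv u=0$ in $\Omega$ and $u=0$ on $\partial\Omega$, and there are $C,\gamma>0$, such that
\begin{equation}\label{eq:mix}
|\langle f,g\circ\Phi_t\rangle|\le Ce^{-\gamma t}\|f\|_{H^1}\|g\|_{H^1}
\end{equation}
for all $t\ge0$ and all $f,g\in H^1(\Omega)$ with $\int f=0$.
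\end{thm}

Equivalently, mean-zero solutions of (\ref{eq:ad}) with $\nu=0$ satisfy $\|\rho(t)\|_{(H^1)^*}\le Ce^{-\gamma t}\|\rho(0)\|_{H^1}$. By density, every $L^2$ datum converges weakly to its mean.

\begin{thm}\label{thm:diss}
Let $\Omega$ be a bounded Lipschitz domain. The field $u$ of Theorem \ref{thm:mix} can be chosen so that, for all $0<\nu\le\frac12$, every mean-zero $L^2$ solution of (\ref{eq:ad}) with Neumann boundary conditions satisfies
\[
\|\rho(t)\|_2\le C\exp\Big(-\frac{ct}{|\log\nu|}\Big)\|\rho(0)\|_2 ,
\]
where $C,c>0$ do not depend on $\nu$.
\end{thm}

\section{Proof Outline}\label{sec:outline}

The starting point is the mechanism of \cite{MSW21}. A tent-shaped shear folds material lines, but its slope jumps between values of opposite sign without passing through zero. A double-sided cone can therefore be invariant and expanding. Line segments in the cone then grow, as long as the expansion outweighs the number of pieces into which they are cut.

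We confine such shears to cells of aspect ratio $\alpha\gg1$, with length comparable to their distance from the wall. Compactly supported, volume preserving, piecewise affine laminates are familiar from the calculus of variations \cite{Con08}. We also need ours to be generated by a Lipschitz flow, and we obtain this by linearising the Jacobian equation in the spirit of \cite{DM90}.

To get a rate of mixing across infinitely many scales, we measure observables by their integrals along segments in the cone. Our norms are modelled on those of Demers and Liverani \cite{DL08}, with the different scales combined in $L^2$. For large $\alpha$ the position of a point across its cell acts as a random phase, so the map is close to a random walk. We transfer the spectral gap of the walk to the map by an argument of Keller--Liverani type \cite{KL99}. A related strong-chaos limit is used for a dynamo problem on the torus in \cite{CSV26}. The geometry of $\Omega$ enters Theorem \ref{thm:mix} only through the following inequality.

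\begin{thm}[Hurri-Syrj\"anen \cite{Hur94}]\label{thm:poinc}
If $\Omega$ is a bounded John domain, there is $C$ such that every locally Lipschitz $f$ satisfies $\inf_{c\in\R}\|f-c\|_2\le C\|\dist(\cdot,\partial\Omega)\nabla f\|_2$.
\end{thm}

We now fix notation. On $\R^d$ we use the maximum norm $|\cdot|$, and $Q(p,s)$ is the open ball of radius $s$ in this norm, a cube. The \emph{local scale} is
\[
\ell(p)=10^{-3}\min\{1,\dist(p,\partial\Omega)\},
\]
abbreviated to $\ell$ when $p$ is understood. The cube $Q(p,100\ell)$ lies in $\Omega$, and on it the local scale changes by at most ten per cent. So by Fubini's theorem, for $g\ge0$,
\begin{equation}\label{eq:fub}
\int_\Omega\ell(p)^{-d}\int_{Q(p,100\ell(p))}g(q)\dd q\dd p\le C\int_\Omega g .
\end{equation}
For any $g:\Omega\to[0,\infty]$ define the lower semicontinuous function $g^*$ and the norm $\|g\|_\star$ by
\[
g^*(p)=\sup_{Q(p,10\ell(p))}g,\qquad \|g\|_\star=\|g^*\|_2 .
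\]
If $q\in Q(p,21\ell)$ then $g(q)\le g^*$ throughout $Q(q,\ell(p))$. Hence $g^{**}(p)^2\le C\ell^{-d}\int_{Q(p,22\ell)}(g^*)^2$, and (\ref{eq:fub}) gives
\begin{equation}\label{eq:star}
\|g^*\|_\star\le C\|g\|_\star .
\end{equation}
This turns local estimates into global ones.

Fix a smooth even probability density $\eta$, supported in $Q(0,1)$ and positive on the closure of $Q(0,\frac12)$, and let $\eta_s=s^{-d}\eta(\cdot/s)$. For $0<\varepsilon\le1$ put $f_\varepsilon(p)=\int f(p+\varepsilon\ell(p)v)\eta(v)\dd v$. Differentiating the kernel gives, for any constant $c$,
\begin{equation}\label{eq:mol1}
\ell|\nabla f_\varepsilon(p)|\le C\varepsilon^{-d-1}\ell^{-d}\int_{Q(p,\varepsilon\ell)}|f-c| .
\end{equation}
We also have
\begin{equation}\label{eq:mol2}
\big\||f_\varepsilon|+\ell|\nabla f_\varepsilon|\big\|_\star\le C\varepsilon^{-d-1}\|f\|_2,\qquad \|f-f_\varepsilon\|_2\le C\varepsilon\|\nabla f\|_2 .
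\end{equation}
The first bound follows from (\ref{eq:mol1}) and (\ref{eq:fub}). The second holds because the maps $p\mapsto p+s\ell(p)v$, with $0\le s\le1$ and $|v|\le1$, are uniformly bi-Lipschitz.

\emph{Until $\alpha$ is fixed in section \ref{sec:gap}, the constants $C,c>0$ do not depend on $\alpha$.}

\section{Non-Monotonic Shears in Cells}\label{sec:cells}

\subsection{The model cell}

Write points of $\R^d$ as $(x,\theta,z)\in\R\times\R\times\R^{d-2}$ and let $\Pi=[-\frac12,\frac12]^d$. We need a non-zero, compactly supported $C^1$ function $\beta$ which is a polynomial of degree at most two on each component of the complement of finitely many hyperplanes. A box spline with $d+2$ directions, any $d$ of them linearly independent, is such a function \cite[Chapter I]{BHR93}.

After a generic linear change of variables, none of the hyperplanes is parallel to the $\theta$-axis. Since $\beta$ has compact support, $\beta_{\theta\theta}$ does not vanish identically. Translating and dilating, we may assume that $\beta$ is supported in the interior of $\Pi$ and that $\beta_{\theta\theta}$ is a non-zero constant on $Q(0,4r_0)$, where $0<r_0\le\frac18$. Let $\mathcal A$ be the finite set of values of $\beta_{\theta\theta}$, which includes $0$.

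For small $\varepsilon>0$ define
\[
H_\varepsilon=(\id+\varepsilon\beta_\theta e_x)\circ(\id+\varepsilon\beta_xe_\theta)^{-1}.
\]
The two bracketed maps are piecewise affine homeomorphisms with the same Jacobian, $1+\varepsilon\beta_{x\theta}$. So $H_\varepsilon$ is a volume preserving piecewise affine homeomorphism. It fixes $z$ and is the identity outside $\Pi$. Writing $X$ for its first component,
\begin{equation}\label{eq:model}
DH_\varepsilon=I+O(\varepsilon),\qquad X-x=\varepsilon\beta_\theta+O(\varepsilon^2),\qquad \partial_\theta X=\varepsilon\beta_{\theta\theta}+O(\varepsilon^2),
\end{equation}
where $\beta_{\theta\theta}$ is evaluated at a point within $O(\varepsilon)$ of the argument. The piecewise linear function $\beta_\theta$ plays the part of the tent profile.

\begin{lemma}\label{lem:flow}
For all small $\varepsilon$, $H_\varepsilon$ is the time-one map of a divergence-free field which is Lipschitz on $[0,1]\times\R^d$ and vanishes outside $\Pi$.
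\end{lemma}

The proof is given in the appendix.

\subsection{Filling the domain}

Choose a maximal family of points $q_k\in\Omega$ for which the cubes $Q(q_k,r_0\ell(q_k)/8)$ are disjoint. Let $\ell_k$ be the power of two in $(\ell(q_k)/2,\ell(q_k)]$. By maximality the cubes $Q(q_k,r_0\ell_k)$ cover $\Omega$. By comparing volumes, each $Q(p,10\ell)$ meets at most $C$ of the cubes $Q(q_k,\ell_k)$, and these all have $\ell/3\le\ell_k\le2\ell$. We can therefore colour the indices $k$ with finitely many colours so that cubes $Q(q_k,\ell_k)$ of the same colour are disjoint.

For each $i\in\Z/d\Z$ we now define a map $F_i$ which shears coordinate $i$ in response to coordinate $i-1$. Call these coordinates $x$ and $y$ respectively, call the rest $z$, and write $q_k=(x_k,y_k,z_k)$. For $\alpha\ge2$, the \emph{stretched coordinates} are $(x,\theta,z)$ with $\theta=\alpha y$.

Fix an integer $J_0>1/r_0$. For $1\le j\le J_0$ and $n\in\Z$, let $\theta_{kjn}=\ell_k(n+j/J_0)$. A \emph{cell} is a box which, in stretched coordinates, has the form
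\[
(x_k,\theta_{kjn},z_k)+\ell_k\Pi .
\]
We \emph{retain} the cell if $|\theta_{kjn}/\alpha-y_k|<\ell_k/2$, in which case it lies in $Q(q_k,\ell_k)$. A \emph{layer} consists of all retained cells with a given $j$ and a given colour. The cells of a layer have disjoint interiors. Number the layers $m=1,\dots,J$.

Avoiding finitely many hyperplanes, choose $\kappa_1,\dots,\kappa_J\in(0,1]$ such that
\begin{equation}\label{eq:generic}
\sum_m\kappa_mA_m\ne0\quad\text{for every non-zero }(A_1,\dots,A_J)\in\mathcal A^J .
\end{equation}
This stops overlapping shears from cancelling. For a small $\delta>0$, let layer $m$ act in each of its cells by the translated and dilated copy of $H_{\delta\kappa_m}$, and as the identity elsewhere. Let $F_i$ be the composition of the $J$ layers, and set
\[
T=F_d\circ\dots\circ F_1 .
\]

The velocity field is obtained by splitting $[0,\frac12]$ into $dJ$ intervals, one for each layer of each $F_i$. During such an interval we run, in every cell of the layer, the affine copy of the field from Lemma \ref{lem:flow}. Time is reparametrised smoothly so that the field vanishes at both ends. We set $u=0$ for $t\in[\frac12,1]$ and extend periodically.

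The Lipschitz constant of a copy is bounded in terms of $\alpha$, uniformly in $\ell_k$. The copies are divergence-free and vanish outside cells with disjoint interiors. Hence $u$ is Lipschitz on $\R\times\R^d$, divergence-free, and zero outside $\Omega$, and $\Phi_1=T$.

We will compare $F_i$ with a \emph{frozen map} $G_i$ of $\Omega\times\R$, in which $\theta$ is an independent variable. Its $m$th layer acts on $Q(q_k,\ell_k/2)\times\R$, for each $k$ of the relevant colour. There it applies the same cell maps to $(x,\theta,z)$, now for all $n\in\Z$, and leaves $y$ unchanged. The map $G_i$ does not depend on $\alpha$, commutes with $\theta\mapsto\theta+1$, and preserves Lebesgue measure. Writing $X(p,\theta)$ for its $x$-component, define
\[
U_i\varphi=\varphi\circ F_i,\qquad P_i\varphi(p)=\int_0^1\varphi\big(p+(X(p,\theta)-x)e_i\big)\dd\theta .
\]
Thus $P_i$ is the Markov operator of a volume preserving random walk which moves only coordinate $i$.

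\subsection{Establishing hyperbolicity}

\begin{prop}\label{prop:local}
We can fix $\delta$, independently of $\alpha$, so that the following hold in stretched coordinates for every $p\in\Omega$.
\begin{itemize}
\item[\textbf{(H1)}] $F_i$ and its partial compositions fix $z$, move $p$ by at most $\ell/10$, and have derivative within $\frac1{10}$ of $I$ in operator norm. The $x$-component $X$ of $F_i$ satisfies $|\partial_\theta X|\ge c$ on each affine piece.
\item[\textbf{(H2)}] In the stretched cube of radius $\ell$ about $p$, $F_i$ is affine on each component of the complement of at most $C$ hyperplanes. Each hyperplane is a graph over $(x,z)$ with slope at most $C$.
\item[\textbf{(H3)}] Both statements hold for $G_i$ in each slice $y=\mathrm{const}$. Moreover $X(p,\cdot)-x$ takes every value in $[-c\ell,c\ell]$.
\end{itemize}
\end{prop}

\begin{proof}
Within this proof, constants are also independent of $\delta$. Each layer has derivative $I+O(\delta)$ and moves $p$ by $O(\delta\ell)$. As $J$ is fixed, the same is true of their compositions. By (\ref{eq:model}),
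\[
\partial_\theta X=\delta\sum_m\kappa_mA_m+O(\delta^2),\qquad A_m\in\mathcal A .
\]
Take $k$ with $p\in Q(q_k,r_0\ell_k)$. Since $J_0>1/r_0$, the point $p$ is within stretched distance $r_0\ell_k$ of the centre of one of the cells belonging to $k$, and that cell is retained. For small $\delta$, the point is still within $2r_0\ell_k$ of the centre when the layer of this cell acts. The corresponding $A_m$ is then non-zero, and (\ref{eq:generic}) gives $|\partial_\theta X|\ge c\delta$.

A stretched cube of radius $2\ell$ meets at most $C$ cells. In this cube each layer is affine off at most $C$ hyperplanes, whose normals are within $O(\delta)$ of those for $\beta$. Pull these back through the earlier layers, one affine piece at a time, and extend the results to full hyperplanes. The normals change by $O(\delta)$, so they keep a definite $\theta$-component. This proves (H2). Both arguments apply unchanged to $G_i$.

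Finally, (\ref{eq:model}) gives $X(p,\theta)-x=\delta Z(\theta)+O(\delta^2\ell)$, where $Z$ is a sum of terms $\kappa_m\ell_k\beta_\theta$, rescaled and made periodic in $\theta$. The function $Z$ has mean zero and a period comparable to $\ell$. It has at most $C$ linear pieces per period, and $|Z'|\ge c$ by (\ref{eq:generic}). One piece has length at least $c\ell$, so the average of $|Z|$ is at least $c\ell$. Hence $\max Z\ge c\ell$ and $\min Z\le-c\ell$. For small $\delta$, continuity in $\theta$ completes (H3).
\end{proof}

We fix such a $\delta$, small enough for Lemma \ref{lem:flow}, and let constants depend on it. Directions in the $i$th cone are normalised as
\[
\mathcal C_i=\{\sigma\in\R^d:\sigma_i=1,\ |\sigma|\le1\}.
\]
The next lemma replaces the growth lemma of \cite{MSW21}: a short segment is stretched by a factor of order $\alpha$, but cut into only boundedly many pieces.

\begin{lemma}\label{lem:growth}
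Let $\alpha$ be large, $p\in\Omega$ and $h=\ell(p)/\alpha$. Let $\Gamma(t)$ be a line with velocity $\sigma\in\mathcal C_{i-1}$. Let $\Delta$ be an interval of length at most $h/2$ with $\Gamma(\Delta)\subset Q(p,2\ell)$. Then $\Delta$ splits into at most $C$ intervals, on each of which $F_i\circ\Gamma$ has constant velocity $\lambda\sigma'$, where
\[
c\alpha\le|\lambda|\le\alpha,\qquad\sigma'\in\mathcal C_i,\qquad|\sigma'-e_i|\le C/\alpha .
\]
\end{lemma}

\begin{proof}
In stretched coordinates $\Gamma$ has velocity $(\sigma_x,\alpha,\sigma_z)$. So $\Gamma(\Delta)$ lies in one cube of (H2), and for large $\alpha$ it crosses each hyperplane at most once. By (H1), the image velocity has $x$-component $\alpha\,\partial_\theta X+O(1)$ and $z$-component $\sigma_z$. Its $\theta$-component is $O(\alpha)$, so its $y$-component is $O(1)$.
\end{proof}

\section{Perturbation from a Random Walk}\label{sec:walk}

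Observables $\varphi$ in this section are locally bounded Borel functions in $L^2(\Omega)$. Write
\[
S_\varphi(p,\sigma,s)=\int_0^s\varphi(p+t\sigma)\dd t .
\]
Let $K=\alpha^{1/(5d)}$. For vectors $v$ with $v_i=0$, define
\[
|v|_i=\sum_{j=1}^{d-1}K^{d-1-j}|v_{i-j}|,\qquad\text{so that}\qquad|v|\le|v|_i\le CK^d|v| .
\]
The weights reflect the fact that each shear contracts just one transverse coordinate. Taking suprema over $\sigma\in\mathcal C_i$, $0<|s|\le\ell$ and $0<|v|\le\ell$ with $v_i=0$, set
\begin{gather*}
w_i\varphi(p)=\sup\frac{|S_\varphi(p,\sigma,s)|}{\ell},\qquad
a_i\varphi(p)=\sup\frac{|S_\varphi(p,\sigma,s)|}{(|s|\ell)^{1/2}},\\
b_i\varphi(p)=\sup\frac{|S_\varphi(p+v,\sigma,s)-S_\varphi(p,\sigma,s)|}{(|v|_i\,\ell)^{1/2}} .
\end{gather*}
Note that $w_i\varphi\le a_i\varphi$. The weak and strong norms are
\[
\|\varphi\|_{w,i}=\|w_i\varphi\|_\star,\qquad\|\varphi\|_{s,i}=\|a_i\varphi\|_\star+\varepsilon_0\|b_i\varphi\|_\star ,
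\]
where $\varepsilon_0\in(0,1)$ is chosen below, independently of $\alpha$. When $\varphi$, $i$ and $p$ are clear we write $w^*,a^*,b^*$ for $(w_i\varphi)^*(p)$ and so on.

We record three elementary facts. First, directly from the definitions and (\ref{eq:star}),
\begin{equation}\label{eq:upper}
\|\varphi\|_{w,i}\le C\big\||\varphi|\big\|_\star,\qquad\|\varphi\|_{s,i}\le C\big\||\varphi|+\ell|\nabla\varphi|\big\|_\star ,
\end{equation}
the latter for locally Lipschitz $\varphi$.

Second, consider any translation $v$ with $|v|\le\ell/3$, and write $v=v_i\sigma+v'$. Translating by $v_i\sigma$ changes only two end pieces of the segment, each of length at most $|v|$. Halving the segment if necessary, we obtain
\begin{equation}\label{eq:shift}
|S_\varphi(p+v,\sigma,s)-S_\varphi(p,\sigma,s)|\le C\big(a^*|v|^{1/2}+b^*|v'|_i^{1/2}\big)\ell^{1/2}.
\end{equation}
Only values of $a_i\varphi$ and $b_i\varphi$ on $Q(p,3\ell)$ are used here.

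Third, for locally Lipschitz $f\in L^2$,
\begin{equation}\label{eq:dual}
|\langle f,\varphi\rangle|\le C\int_\Omega(|f|+\ell|\nabla f|)^*\,(w_i\varphi)^* .
\end{equation}
To see this, take a partition of unity $\chi_k$ subordinate to the cubes $Q(q_k,\ell_k/2)$, with $|\nabla\chi_k|\le C/\ell_k$. Integrating by parts along lines parallel to $e_i$ bounds $|\int\chi_kf\varphi|$ by $C\ell_k^d\sup(|f|+\ell|\nabla f|)\sup w_i\varphi$, with suprema over that cube. Now sum over $k$, using bounded overlap.

\subsection{Establishing a Lasota--Yorke inequality}

\begin{prop}\label{prop:LY}
There is $\varepsilon_0$ such that, for all large $\alpha$,
\[
w_{i-1}(U_i\varphi)\le C(w_i\varphi)^*,\qquad\|U_i\varphi\|_{s,i-1}\le\tfrac12\|\varphi\|_{s,i}+C\|\varphi\|_{w,i}.
\]
\end{prop}

\begin{proof}
Let $\Gamma(t)=p+t\sigma$ with $\sigma\in\mathcal C_{i-1}$ and $0\le t\le s\le\ell$. Negative $s$ is handled identically. Cut $[0,s]$ into at most $2s/h+1$ \emph{blocks} of length at most $h/2$.

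On an interval $\Delta$ where $F_i\circ\Gamma$ has velocity $\lambda\sigma'$ and starts at $q$, the integral of $\varphi\circ F_i\circ\Gamma$ equals $\lambda^{-1}S_\varphi(q,\sigma',\lambda|\Delta|)$. By Lemma \ref{lem:growth}, any subinterval $\Delta$ of a block therefore satisfies
\begin{equation}\label{eq:piece}
\Big|\int_\Delta\varphi(F_i\Gamma(t))\dd t\Big|\le C\min\big\{h\,w^*,\ (h|\Delta|)^{1/2}a^*\big\}.
\end{equation}
Summing the first bound over blocks gives $|S_{U_i\varphi}(p,\sigma,s)|\le C(s+h)w^*$, which proves the first claim. Using this for $s\ge h$, and the second bound in (\ref{eq:piece}) for $s<h$, we get
\begin{equation}\label{eq:LYa}
a_{i-1}(U_i\varphi)(p)\le C\alpha^{-1/2}a^*+Cw^* .
\end{equation}

Next we compare $\Gamma$ with $\Gamma+v$, where $v_{i-1}=0$. If $|v|>\ell/4$, we bound the two integrals separately, and their difference is at most $C\ell w^*\le C(|v|\ell)^{1/2}a^*$. So let $|v|\le\ell/4$. Over one block, both segments lie in a single cube of (H2).

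Along $\Gamma$, the height $\theta$ above any of the hyperplanes increases at rate at least $\alpha/2$. Translation by $v$ changes this height by at most $C|v|$. So $\Gamma(t)$ and $\Gamma(t)+v$ lie in the same affine piece, except for $t$ in at most $C$ intervals of length $C|v|/\alpha$. By (\ref{eq:piece}), applied to both segments, these exceptional intervals contribute at most $C\alpha^{-1}(|v|\ell)^{1/2}a^*$ per block.

On each of the remaining intervals the two images are parallel, and differ by the vector $\tilde v=DF_i\,v$. By (H1),
\[
|\tilde v|\le\tfrac{11}{10}|v|,\qquad\tilde v_y=O(|v|/\alpha),\qquad\tilde v_z=v_z .
\]
Since $|\sigma'-e_i|\le C/\alpha$, the vector $v'=\tilde v-\tilde v_x\sigma'$ has $v'_x=0$, $v'_y=O(|v|/\alpha)$ and $v'_z=v_z+O(|v|/\alpha)$. Each $z$-coordinate has $K$ times less weight in $|\cdot|_i$ than in $|\cdot|_{i-1}$. So, for large $\alpha$,
\[
|v'|_i\le K^{-1}|v|_{i-1}+CK^d\alpha^{-1}|v|\le2K^{-1}|v|_{i-1}.
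\]
By (\ref{eq:shift}) and $|\lambda|\ge c\alpha$, such an interval contributes at most $C\alpha^{-1}(a^*+K^{-1/2}b^*)(|v|_{i-1}\ell)^{1/2}$. There are at most $C\alpha$ intervals in all, so
\begin{equation}\label{eq:LYb}
b_{i-1}(U_i\varphi)(p)\le CK^{-1/2}b^*+Ca^* .
\end{equation}
Take $\|\cdot\|_\star$ in (\ref{eq:LYa}) and (\ref{eq:LYb}), using (\ref{eq:star}). Choose $\varepsilon_0$ so that $C\varepsilon_0\le\frac14$. Then take $\alpha$ so large that $C\alpha^{-1/2}\le\frac14$ and $CK^{-1/2}\le\frac12$.
\end{proof}

\subsection{Establishing a spectral gap for the walk}

\begin{prop}\label{prop:walk}
We have $|P_i\varphi|\le Cw_i\varphi$ pointwise. There is $\tau<1$, independent of $\alpha$, such that for all $n\ge0$ and all mean-zero $\varphi$,
\[
\|P_{i-n+1}\cdots P_i\varphi\|_{w,i-n}\le C\tau^n\|\varphi\|_{w,i}.
\]
\end{prop}

\begin{proof}
By (H3), $X(p,\cdot)$ has a period comparable to $\ell$. It has at most $C$ linear pieces per period, with slopes between $c$ and $1$ in modulus. So $P_i\varphi(p)$ is a sum of at most $C$ integrals of $\varphi$ along segments of $p+[-\ell/10,\ell/10]e_i$, with coefficients at most $C/\ell$. This proves the first claim. It also shows that the step $X-x$ has density at most $C/\ell$, and by (H3) this density is at least $c/\ell$ on $[-c\ell,c\ell]$.

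Let $M$ be a product of $d$ consecutive operators $P_j$. It moves each coordinate once, so for some $c_1\in(0,1)$ its transition density satisfies
\begin{equation}\label{eq:kernel}
c\,\ell^{-d}\mathbf 1_{Q(p,c_1\ell)}\le M(p,\cdot)\le C\ell^{-d}\mathbf 1_{Q(p,\ell)} .
\end{equation}
Let $V(p)$ be the variance of $\varphi$ under the uniform distribution on $Q(p,c_1\ell)$. As $M$ preserves volume,
\[
\|\varphi\|_2^2-\|M\varphi\|_2^2=\int_\Omega\big(M(\varphi^2)-(M\varphi)^2\big)\ge c\int_\Omega V .
\]

Put $\varepsilon=c_1/4$. By (\ref{eq:mol1}), $\ell^2|\nabla\varphi_\varepsilon|^2\le CV$. Also
\[
|\varphi(p)-\varphi_\varepsilon(p)|^2\le C\ell^{-d}\int_{Q(p,\varepsilon\ell)}|\varphi(p)-\varphi(q)|^2\dd q .
\]
Each pair $p,q$ appearing here lies in $Q(p',c_1\ell(p'))$ for every $p'\in Q(p,\varepsilon\ell)$. Averaging over $p'$ and using Fubini's theorem gives $\|\varphi-\varphi_\varepsilon\|_2^2\le C\int V$. Theorem \ref{thm:poinc}, applied to $\varphi_\varepsilon$, now yields $\|\varphi\|_2^2\le C\int V$ for mean-zero $\varphi$. Hence $M$ is a strict contraction on mean-zero $L^2$.

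It remains to change norms. The first claim gives $\|P_i\varphi\|_2\le C\|\varphi\|_{w,i}$, and with (\ref{eq:upper}) it shows that each $P_i$ is bounded between the weak norms. The upper bound in (\ref{eq:kernel}), with (\ref{eq:fub}) and (\ref{eq:upper}), shows that $M$ is bounded from $L^2$ to each weak norm. Use the first operator to enter $L^2$, the last $d$ to leave it, and the contraction in between.
\end{proof}

\subsection{Establishing the approximation}

\begin{prop}\label{prop:approx}
For large $\alpha$, $\|(U_i-P_i)\varphi\|_{w,i-1}\le C\alpha^{-1/10}\|\varphi\|_{s,i}$.
\end{prop}

\begin{proof}
Fix $p$, let $\varepsilon=\alpha^{-2/5}$, and define $\psi=\varphi*\eta_{\varepsilon\ell(p)}$ on $Q(p,50\ell)$. Since $K^d\varepsilon=\alpha^{-1/5}$, (\ref{eq:shift}) gives
\[
w_i(\varphi-\psi)\le C\alpha^{-1/10}(a^{**}+b^{**})\quad\text{on }Q(p,10\ell).
\]
By the pointwise bounds in Propositions \ref{prop:LY} and \ref{prop:walk}, the same estimate holds for $w_{i-1}((U_i-P_i)(\varphi-\psi))(p)$.

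We turn to $\psi$. Integration by parts along $e_i$ gives
\begin{equation}\label{eq:psi}
|\psi|+\varepsilon\ell|\nabla\psi|\le C\varepsilon^{-1}w^*\quad\text{on }Q(p,5\ell).
\end{equation}
Consider the boundedly many $k$ for which $Q(q_k,\ell_k)$ meets $Q(p,5\ell)$. Their largest $\ell_k$, call it $\vartheta$, is a $\theta$-period of $X(q,\cdot)$ for all $q\in Q(p,2\ell)$.

Let $\Gamma$ be as in Proposition \ref{prop:LY}, with $y$-coordinate $y(t)$. Divide $[0,s]$ into intervals of length $\vartheta/\alpha$. Discard the remainder, and discard every interval on which $y(t)$ comes within $5h$ of one of the values $y_k\pm\ell_k/2$. The total length discarded is at most $Ch$.

Take a surviving interval, starting at the point $q$ of $\Gamma$. On it, $F_i$ and $G_i$ use exactly the same cells. The frozen map does not depend on $y$ there, and is uniformly Lipschitz in $(x,z)$. Since $\Gamma(t)=q+O(h)$ and $F_i$ changes $y$ by $O(h)$,
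\begin{align*}
F_i\Gamma(t)&=q+\big(X(q,\alpha y(t))-q_i\big)e_i+O(h),\\
P_i\psi(\Gamma(t))&=P_i\psi(q)+O(h\sup|\nabla\psi|).
\end{align*}
The phase $\alpha y(t)$ runs uniformly through one period. So the averages of $U_i\psi$ and $P_i\psi$ over this interval both equal $P_i\psi(q)+O(h\sup|\nabla\psi|)$. Summing and using (\ref{eq:psi}),
\[
|S_{(U_i-P_i)\psi}(p,\sigma,s)|\le C\ell h\sup|\nabla\psi|+Ch\sup|\psi|\le C\alpha^{-1/5}\ell\,w^* .
\]
Add the two estimates and apply (\ref{eq:star}).
\end{proof}

\subsection{Establishing exponential mixing}\label{sec:gap}

Let $U=U_1\cdots U_d$, so that $U\varphi=\varphi\circ T$, and write $\|\cdot\|_s=\|\cdot\|_{s,d}$.

\begin{prop}\label{prop:gap}
For large $\alpha$ there is $\mu<1$ such that $\|U^n\varphi\|_s\le C\mu^n\|\varphi\|_s$ for all mean-zero $\varphi$.
\end{prop}

\begin{proof}
Let $\varphi_0=\varphi$ and $\varphi_{n+1}=U_{d-n}\varphi_n$. Let $\mathsf s_n$ and $\mathsf w_n$ be the strong and weak norms of $\varphi_n$ with index $d-n$. Write $\varphi_{n+1}=P_{d-n}\varphi_n+e_n$. Each $e_n$ has mean zero, so iterating this identity and using Propositions \ref{prop:walk} and \ref{prop:approx} gives
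\[
\mathsf w_n\le C\tau^n\mathsf s_0+C\alpha^{-1/10}\sum_{k<n}\tau^{n-1-k}\mathsf s_k .
\]
Proposition \ref{prop:LY} gives $\mathsf s_{n+1}\le\frac12\mathsf s_n+C\mathsf w_n$. Fix $\mu_0$ with $\max\{\tau,\frac12\}<\mu_0<1$, and let $\mathsf m_n=\max_{k\le n}\mu_0^{-k}\mathsf s_k$. Then
\[
\mu_0^{-n-1}\mathsf s_{n+1}\le\Big(\frac1{2\mu_0}+C\alpha^{-1/10}\Big)\mathsf m_n+C\mathsf s_0 .
\]
For large $\alpha$ the bracket is less than one, so $\mathsf m_n\le C\mathsf s_0$ for all $n$. Take $\mu=\mu_0^d$.
\end{proof}

We now fix $\alpha$, and allow constants to depend on it.

\begin{lemma}\label{lem:H1}
Let $W$ be a linear contraction of $L^2$ with $W1=1$. Suppose that $\|W^n\varphi\|_s\le C\mu^n\|\varphi\|_s$ for all mean-zero $\varphi$, with $\mu<1$. Then $|\langle f,W^ng\rangle|\le C\mu^{n/(2d+3)}\|f\|_{H^1}\|g\|_{H^1}$ whenever $\int f=0$.
\end{lemma}

\begin{proof}
Let $f$ and $g$ have unit $H^1$ norm, and let $\tilde g$ be $g_\varepsilon$ minus its mean. Then
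\[
\langle f,W^ng\rangle=\langle f,W^n(g-g_\varepsilon)\rangle+\langle f-f_\varepsilon,W^n\tilde g\rangle+\langle f_\varepsilon,W^n\tilde g\rangle .
\]
By (\ref{eq:mol2}) the first two terms are $O(\varepsilon)$. By (\ref{eq:dual}), (\ref{eq:upper}) and (\ref{eq:mol2}) the third is $O(\mu^n\varepsilon^{-2d-2})$. Take $\varepsilon=\mu^{n/(2d+3)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
The field $u$ of section \ref{sec:cells} has the required regularity, periodicity and boundary values. Proposition \ref{prop:gap} and Lemma \ref{lem:H1} give (\ref{eq:mix}) at integer times. For $0\le t'\le1$ we have $g\circ\Phi_{n+t'}=U^n(g\circ\Phi_{t'})$. As the maps $\Phi_{t'}$ are uniformly bi-Lipschitz, $\|g\circ\Phi_{t'}\|_{H^1}\le C\|g\|_{H^1}$, and (\ref{eq:mix}) follows for all times.
\end{proof}

\section{Perturbation by Diffusion}\label{sec:diff}

The general arguments of \cite{CDE20,FI19} turn exponential mixing into a dissipation time of order $|\log\nu|^2$. To remove the square we use the idea, from \cite{ELM}, of comparing (\ref{eq:ad}) with a second dissipative evolution. Ours uses a weak nonlocal noise, which is a small perturbation in the strong norm.

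Let $\Omega$ be Lipschitz and $\zeta=\sqrt\nu$. Constants do not depend on $\nu$. Define
\[
\Lambda\varphi(p)=\int_\Omega\eta_\zeta(p-q)\big(\varphi(p)-\varphi(q)\big)\dd q,
\]
\[
E(\varphi)=\langle\Lambda\varphi,\varphi\rangle=\frac12\iint_{\Omega\times\Omega}\eta_\zeta(p-q)|\varphi(p)-\varphi(q)|^2\dd p\dd q .
\]
The operator $\Lambda$ is self-adjoint, with $0\le\Lambda\le2$ and $\Lambda1=0$.

\subsection{Establishing mixing with noise}

\begin{prop}\label{prop:noise}
There are $\varepsilon_1\in(0,\frac12]$ and $\gamma_1>0$, independent of $\nu$, such that $R=I-\varepsilon_1\Lambda$ satisfies
\[
|\langle f,(UR)^ng\rangle|\le Ce^{-\gamma_1n}\|f\|_{H^1}\|g\|_{H^1}\quad\text{whenever }\textstyle\int f=0 .
\]
\end{prop}

\begin{proof}
We first show that $\|\Lambda\varphi\|_s\le C\|\varphi\|_s$, dropping the index $d$ from $w,a,b$. Write $\Lambda\varphi=\chi\varphi-\psi$, where $\chi=\eta_\zeta*\mathbf 1_\Omega$ and $\psi=\eta_\zeta*(\varphi\mathbf 1_\Omega)$.

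Suppose that $\ell(p)\ge4\zeta$. On $Q(p,3\ell)$ we have $\chi=1$, and $\psi$ is an average of translates of $\varphi$ by at most $\ell/4$. So $a(\Lambda\varphi)+b(\Lambda\varphi)\le C(a^*+b^*)$ at $p$.

Suppose instead that $\ell(p)<4\zeta$. Then $\ell^j|\nabla^j\chi|\le C$ for $j=0,1,2$, and integration by parts along segments gives $a(\chi\varphi)\le Ca^*$. For $b$, write
\[
(\chi\varphi)(\cdot+v)-\chi\varphi=\chi\,\big(\varphi(\cdot+v)-\varphi\big)+\big(\chi(\cdot+v)-\chi\big)\varphi(\cdot+v).
\]
The function $\chi(\cdot+v)-\chi$ has size $O(|v|/\ell)$ and gradient $O(|v|/\ell^2)$. Integrating both terms by parts gives $b(\chi\varphi)\le C(a^*+b^*)$. Next apply (\ref{eq:dual}), with $f$ a translate of $\eta_\zeta$ or of one of its derivatives. Since the local scale is at most $C\zeta$ on the support of $f$, we get
\[
|\psi|+\ell|\nabla\psi|\le C\zeta^{-d}\int_{\Omega\cap Q(p,C\zeta)}(w\varphi)^*\quad\text{on }Q(p,3\ell).
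\]
The right side also bounds $a\psi(p)+b\psi(p)$. Taking a supremum over nearby $p$ only enlarges the cube $Q(p,C\zeta)$ by a bounded factor. So by Young's inequality this term contributes at most $C\|\varphi\|_{w,d}$. Together with (\ref{eq:star}), this proves the bound on $\Lambda$.

Every $\Lambda\varphi$ has mean zero, and
\[
(UR)^n=U^n-\varepsilon_1\sum_{k<n}U^{n-k}\Lambda(UR)^k .
\]
Fix $\mu_1\in(\mu,1)$. For small $\varepsilon_1$, Proposition \ref{prop:gap} and induction on $n$ give $\|(UR)^n\varphi\|_s\le C\mu_1^n\|\varphi\|_s$ for mean-zero $\varphi$. Since $0\le R\le I$ and $R1=1$, Lemma \ref{lem:H1} applies to $W=UR$.
\end{proof}

\subsection{Establishing enhanced dissipation}

\begin{lemma}\label{lem:form}
For $f\in H^1(\Omega)$ we have $E(f)\le C\nu\|\nabla f\|_2^2$. For each $g\in L^2(\Omega)$ there is $g^\flat\in H^1(\Omega)$ with $\|g-g^\flat\|_2^2+\nu\|\nabla g^\flat\|_2^2\le CE(g)$.
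\end{lemma}

\begin{proof}
For the first claim, extend $f$ minus its mean to $\tilde f\in H^1(\R^d)$ with $\|\nabla\tilde f\|_{L^2}\le C\|\nabla f\|_2$. Then use $\|\tilde f(\cdot+v)-\tilde f\|_{L^2}\le C|v|\,\|\nabla\tilde f\|_{L^2}$.

For the second, let $k(p,q)=\eta_{\zeta/2}(p-q)/(\eta_{\zeta/2}*\mathbf 1_\Omega)(p)$ and $g^\flat(p)=\int_\Omega k(p,q)g(q)\dd q$. The denominator is bounded below on $\Omega$, because $\Omega$ is Lipschitz. Hence $k+\zeta|\nabla_pk|\le C\eta_\zeta(p-q)$. Now $g^\flat(p)-g(p)$ and $\nabla g^\flat(p)$ are the integrals of $g(q)-g(p)$ against $k$ and $\nabla_pk$ respectively. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diss}]
Let $\rho$ be a mean-zero solution with $\|\rho(0)\|_2=1$. Put $\rho_n=\rho(n)$ and
\[
D_n=\|\rho_n\|_2^2-\|\rho_{n+1}\|_2^2=2\nu\int_n^{n+1}\|\nabla\rho\|_2^2\dd t .
\]
During the second half of each period, $\rho$ solves the Neumann heat equation, so $\|\nabla\rho\|_2$ does not increase. Therefore
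\begin{equation}\label{eq:grad}
\nu\|\nabla\rho_{n+1}\|_2^2\le D_n .
\end{equation}

Let $r_n=\rho_{n+1}-U^{-1}\rho_n$, and recall that $U$ is unitary. Given $g\in H^1$, test (\ref{eq:ad}) on $[n,n+1]$ against the solution of the transport equation which equals $g$ at time $n+1$. Its gradient has norm at most $C\|\nabla g\|_2$, so
\[
|\langle r_n,g\rangle|\le CD_n^{1/2}\,\nu^{1/2}\|\nabla g\|_2 .
\]
With (\ref{eq:grad}), this gives $\|r_n\|_2^2=D_n+2\langle r_n,\rho_{n+1}\rangle\le CD_n$. Splitting $g=g^\flat+(g-g^\flat)$ as in Lemma \ref{lem:form}, we conclude that
\begin{equation}\label{eq:err}
|\langle r_n,g\rangle|\le CD_n^{1/2}E(g)^{1/2}\quad\text{for all }g\in L^2 .
\end{equation}

Fix $N\ge2$, and define $g_N=\rho_N$ and $g_n=URg_{n+1}$. As $R^2\le R$, we have $\|g_{n+1}\|_2^2-\|g_n\|_2^2\ge\varepsilon_1E(g_{n+1})$. Hence $\sum_{n=2}^NE(g_n)\le C$. Moreover
\[
\langle\rho_{n+1},g_{n+1}\rangle-\langle\rho_n,g_n\rangle=\varepsilon_1\langle\Lambda\rho_{n+1},g_{n+1}\rangle+\langle r_n,Rg_{n+1}\rangle .
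\]
Both terms on the right are at most $CD_n^{1/2}E(g_{n+1})^{1/2}$ in modulus. For the first, use Cauchy--Schwarz for the form $E$, Lemma \ref{lem:form} and (\ref{eq:grad}). For the second, use (\ref{eq:err}) and $E(Rg)\le E(g)$. Summing over $1\le n<N$,
\[
\|\rho_N\|_2^2\le|\langle\rho_1,(UR)^{N-1}\rho_N\rangle|+C\Big(\sum_{n<N}D_n\Big)^{1/2}.
\]
By (\ref{eq:grad}), $\rho_1$ and $\rho_N$ have $H^1$ norm at most $C\nu^{-1/2}$. So Proposition \ref{prop:noise} yields
\[
\|\rho_N\|_2^2\le C\nu^{-1}e^{-\gamma_1N}+C\big(1-\|\rho_N\|_2^2\big)^{1/2}.
\]
Choose $N\le C|\log\nu|$ so that the first term is at most $\frac14$. The inequality then forces $\|\rho_N\|_2^2\le1-c$. By periodicity this estimate can be iterated, and $\|\rho(t)\|_2$ is non-increasing in between.
\end{proof}

\section{Final Remarks}\label{sec:final}

The regularity in Theorem \ref{thm:mix} cannot be raised to $C^1$. The following is a rigorous form of the usual wall argument \cite{CL03,Gou07}.

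\begin{prop}
Let $\partial\Omega$ be $C^2$. Let $u$ be divergence-free and zero on $\partial\Omega$, with $\nabla u$ bounded and uniformly continuous on $[0,\infty)\times\overline\Omega$. Then (\ref{eq:mix}) fails for every $\gamma>0$.
\end{prop}

\begin{proof}
Let $r$ be the Euclidean distance to the wall. On the wall the tangential derivatives of $u$ vanish, so incompressibility forces the normal derivative of the normal component to vanish too. Given $\varepsilon>0$, there is therefore a small $r_1>0$ such that $|u\cdot\nabla r|\le\varepsilon r$ for $r\le r_1$.

Let $s=r_1e^{-\varepsilon t}$ and $g=(r-r_1)_+$, and let $f$ be $(s-r)_+$ minus its mean. Then $g\circ\Phi_t$ vanishes where $r<s$. Hence $|\langle f,g\circ\Phi_t\rangle|\ge cs^2$, while $\|f\|_{H^1}$ and $\|g\|_{H^1}$ stay bounded. So (\ref{eq:mix}) would require $\gamma\le2\varepsilon$.
\end{proof}

The time scale in Theorem \ref{thm:diss} is also optimal, for a standard reason. Take a smooth mean-zero $\rho_0$ of unit norm and test (\ref{eq:ad}) against $\rho_0\circ\Phi_t^{-1}$, whose gradient grows at most exponentially when $u$ is Lipschitz. This gives $\|\rho(t)\|_2\ge1-C\sqrt\nu\,e^{Ct}$, so no fixed fraction of the norm is lost before a time of order $|\log\nu|$.

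We have made no attempt to optimise the construction, and the rate $\gamma$ is not explicit. The field is prescribed kinematically, with structure on every scale near the wall. Two natural questions are not settled here. The first is whether (\ref{eq:mix}) holds uniformly in $\nu$ for solutions of (\ref{eq:ad}), which would give an asymptotic decay rate independent of the diffusivity. The second is whether, for $d\ge3$, a no-slip field with the properties of Theorems \ref{thm:mix} and \ref{thm:diss} can be taken independent of time.

\section{Appendix}\label{sec:app}

Here we prove Lemma \ref{lem:flow}. The obvious path $t\mapsto H_{t\varepsilon}$ is not suitable, because its kinks move through the material and its velocity may jump across them. We construct a path whose kinks are carried with the fluid.

\subsection{Solving the divergence equation}

The hyperplanes of $\beta$ cut the interior of $\Pi$ into finitely many convex open sets $O$. For $p\in O$ let $\varpi(p)=\dist(p,\partial O)$. Let $\mathcal Y$ be the Banach algebra of functions on the union of these sets with finite norm
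\[
\|g\|_{\mathcal Y}=\sup|g|+\sup_{0<|p-q|<\varpi(p)/2}\Big(\frac{\varpi(p)}{|p-q|}\Big)^{1/2}|g(p)-g(q)| ,
\]
and let $\mathcal Y_0$ be its mean-zero subspace. Let $\mathcal X$ be the Banach space of Lipschitz fields $\xi$ on $\R^d$ which vanish outside $\Pi$ and have the entries of $\nabla\xi$ in $\mathcal Y$, with norm $\|\nabla\xi\|_{\mathcal Y}$.

We claim that $\dv:\mathcal X\to\mathcal Y_0$ has a bounded linear right inverse $\mathcal B$. The sets $O$ are connected to one another through their facets. For each shared facet, fix a smooth field supported near its centre, with non-zero flux through it. Subtracting the divergence of a suitable linear combination of these fields, we reduce to the case where $g$ has mean zero on every $O$.

On $O$, fix $\omega\in C_c^\infty(O)$ with $\int\omega=1$, and use the Bogovski\u\i{} operator
\[
Bg(p)=\int_Og(q)\,k(p,q)\dd q,\qquad k(p,q)=(p-q)\int_1^\infty\omega\big(q+s(p-q)\big)s^{d-1}\dd s .
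\]
The field $Bg$ vanishes outside $O$, and $\dv Bg=g\mathbf 1_O$ when $\int_Og=0$. The operator is pseudodifferential of order $-1$, so $\|Bg\|_{C^{1,1/2}(O)}\le C\|g\|_{C^{0,1/2}(\R^d)}$ for $g$ supported in $O$; see \cite[\S3]{CM10}.

Differentiating the formula gives $|\nabla_p^jk|\le C|p-q|^{1-d-j}$ for $p,q\in O$ and $j\le2$. If $k(p,q)\ne0$, then $p=(1-s^{-1})q+s^{-1}q'$ for some $q'\in\operatorname{supp}\omega$ and $s\ge1$. Convexity then gives $\varpi(p)\ge c/s$, so $|p-q|\le C\varpi(p)$. In particular $|Bg|\le C\varpi\sup|g|$.

Now let $\|g\|_{\mathcal Y}=1$, fix $p\in O$ and write $\varpi=\varpi(p)$. Take a cutoff $\chi$ equal to $1$ on $Q(p,\varpi/3)$ and supported in $Q(p,\varpi/2)$, with $|\nabla\chi|\le C/\varpi$. On $Q(p,\varpi/4)$, the kernel bounds and the restriction on its support give
\[
|\nabla^jB((1-\chi)g)|\le C\varpi^{1-j},\qquad j=1,2 .
\]
Since $\|\chi g\|_{C^{0,1/2}}\le C\varpi^{-1/2}$, the $\frac12$-H\"older seminorm of $\nabla B(\chi g)$ is at most $C\varpi^{-1/2}$. Interpolating with $|B(\chi g)|\le C\varpi$ on this cube gives $|\nabla B(\chi g)|\le C$ there. Thus $\|\nabla Bg\|_{\mathcal Y}\le C$. As $Bg$ tends to zero at $\partial O$, it is Lipschitz on $\R^d$. Summing over the sets $O$ proves the claim.

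\subsection{Constructing the flow}

The map $\mathcal J(\xi)=\det(I+\nabla\xi)-1$ is a continuous polynomial from $\mathcal X$ to $\mathcal Y_0$. Its values have mean zero because $\xi$ has compact support, and its derivative at $0$ is $\dv$. By the inverse function theorem,
\[
\xi\mapsto\big(\xi-\mathcal B\dv\xi,\ \mathcal J(\xi)\big)
\]
is a diffeomorphism from a neighbourhood of $0$ in $\mathcal X$ onto a ball in $\ker(\dv)\times\mathcal Y_0$. We may assume that every $\xi$ in this neighbourhood has Lipschitz constant at most $\frac12$.

For small $\varepsilon$ the fields $\xi_0=\varepsilon\beta_xe_\theta$ and $\xi_1=\varepsilon\beta_\theta e_x$ lie in the neighbourhood, and $\mathcal J(\xi_0)=\mathcal J(\xi_1)$. The straight segment between their images pulls back to a smooth path $\xi_t$ in $\mathcal X$ along which $\mathcal J$ is constant. The maps
\[
f_t=(\id+\xi_t)\circ(\id+\xi_0)^{-1}
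\]
are bi-Lipschitz with Jacobian one, and they join the identity to $H_\varepsilon$. They form the flow of the field $(\partial_t\xi_t)\circ(\id+\xi_t)^{-1}$, which is Lipschitz in time and space and vanishes outside $\Pi$. This field is divergence-free because its flow preserves volume. \qed

\end{document}
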